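\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\vol}{\op{vol}}
\newcommand{\id}{\op{id}}
\newcommand{\St}{\op{St}}
\newcommand{\tr}{\op{tr}}

\begin{document}

\title[Rigidity via volume growth]{Rigidity of real and complex hyperbolic manifolds via volume growth}
\author{Claude}
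\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete real hyperbolic manifold of dimension at least $3$, or a complete complex hyperbolic manifold of complex dimension at least $2$. Let $\theta(x)$ be its asymptotic volume ratio at $x\in M$. We prove that every $L$-bi-Lipschitz deformation of $M$ is homotopic to a smooth map whose distortion at each point $x$ is at most
$$C\left(\frac{\theta(x)}{\vol B(x,1)}\right)^{c},$$
where $C,c>0$ depend only on $L$ and the dimension. There is no hypothesis on the injectivity radius or on the fundamental group. The case $\theta=0$ extends Sullivan's rigidity theorem to complex hyperbolic manifolds. The general case is a quantitative form of Sullivan's theorem, and it yields McMullen's exponential inflexibility estimate in all dimensions, real and complex. The proof weights a submartingale attached to the boundary map by a Poincar\'e series.
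\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the real hyperbolic space $\mathbb H^n_{\R}$, $n\ge 3$, or the complex hyperbolic space $\mathbb H^n_{\mathbb C}$, $n\ge 2$, normalized to have maximal sectional curvature $-1$. Let $G=\op{Isom}(X)$. By an \emph{$X$-manifold} we mean a quotient $M=\Ga\backslash X$ by a torsion-free discrete subgroup $\Ga<G$. A homotopy equivalence $M\to M'$ between $X$-manifolds is called an \emph{$L$-deformation} of $M$ if its lift to $X$ is an $(L,L)$-quasi-isometry. Every $L$-bi-Lipschitz homeomorphism is an example. We say that $M$ is \emph{rigid} if, for every $L$, all its $L$-deformations are homotopic to isometries.

Closed $X$-manifolds are rigid by Mostow \cite{Mo}. In infinite volume, the relevant quantity is the \emph{asymptotic volume ratio}
$$\theta(x):=\lim_{R\to\infty}\frac{\vol B_M(x,R)}{\vol B_X(R)}\in[0,1],\qquad x\in M.$$
The ratio on the right is non-increasing in $R$. For $X=\mathbb H^n_\R$, Sullivan \cite{Su} proved that $M$ is rigid whenever $\theta=0$, or equivalently, whenever $\Ga$ acts conservatively on the sphere at infinity. This theorem raises two problems.

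The first is whether it holds for complex hyperbolic manifolds. For the other irreducible symmetric spaces of non-compact type and dimension at least $3$, every quasi-isometry is at bounded distance from an isometry (\cite{Pa}, \cite{KL}), so this is the only remaining case. Mostow's argument and the theorems of Yue \cite{Yu} and Hersonsky--Paulin \cite{HP} apply when the geodesic flow is ergodic for the Liouville measure. That condition is much stronger than $\theta=0$.

The second is whether it is stable: if $\theta(x)$ is small, is every deformation almost isometric near $x$? Estimates of this kind are called inflexibility theorems. For $X=\mathbb H^3_\R$, McMullen \cite[Section 2.4]{Mc} showed that the distortion decays exponentially with the depth in the convex core, provided the injectivity radius there is bounded above and below. Brock--Bromberg \cite{BB} dispensed with these bounds at points of the thick part, with constants depending on the topology of the boundary. Neither theorem contains Sullivan's, which allows arbitrary discrete groups.

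As far as we know, both problems were open. Our main theorem answers both affirmatively.

\begin{theorem}\label{main}
For each $L\ge1$, there exist $C,c>0$, depending only on $X$ and $L$, such that every $L$-deformation $M\to M'$ of an $X$-manifold is homotopic to a smooth map $F:M\to M'$ satisfying
$$\big\|F^*g_{M'}-g_M\big\|_x\le C\left(\frac{\theta(x)}{\vol B_M(x,1)}\right)^{c}\quad\text{for all }x\in M .$$
\end{theorem}

\begin{remark}
The map $F$ is the barycentric extension of the boundary map, and we do not claim that it is a diffeomorphism. The constants come from a compactness argument and are not explicit. By monotonicity, $\theta(x)$ may be replaced by the volume ratio of any one ball centered at $x$.
\end{remark}

When $\theta=0$, we obtain the complex hyperbolic version of Sullivan's theorem, together with a new proof in the real case.

\begin{theorem}\label{sullivan}
Let $M=\Ga\backslash X$ be an $X$-manifold. Then
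$$\text{either}\quad \theta>0\text{ on }M\quad\text{or}\quad M\text{ is rigid}.$$
In particular, $M$ is rigid if $\Ga$ acts conservatively on $\partial X$ for the Lebesgue measure, or if the injectivity radius of $M$ is bounded above.
\end{theorem}

For instance, every regular cover of a closed complex hyperbolic manifold of complex dimension at least $2$, other than the universal cover, has bounded injectivity radius and is therefore rigid. Its geodesic flow need not be ergodic.

We also obtain McMullen's estimate for every $X$.

\begin{corollary}\label{inflex}
In Theorem \ref{main}, suppose that the injectivity radius of $M$ lies in $[r_0,r_1]\subset(0,\infty)$ at all points of $B_M(x,R)$. Then
$$\big\|F^*g_{M'}-g_M\big\|_x\le C'e^{-c'R},$$
where $C',c'>0$ depend only on $X,L,r_0,r_1$.
\end{corollary}

\subsection*{On the proof of Theorem \ref{main}}
Let $f$ be the boundary map of the deformation and let $o\in X$ be a lift of $x$. We average the differential and the Jacobian of $f$ separately, and form the dilatation of the averages. Along a random path from $o$ to the boundary, this is a bounded submartingale. Its expected total increase is therefore bounded.

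Suppose that $o$ and another orbit point $\ga o$ lie in different directions as seen from $z\in X$. We show that one of the two corresponding submartingales must increase near $z$, by an amount determined by the distance from $f$ to $G$ at $z$ (Theorem \ref{two}). This quantifies Sullivan's observation \cite{Su} that a non-trivial conformal structure cannot be nearly constant in two charts which differ by an inversion.

On the other hand, $M$ loses volume when geodesics issuing from $x$ meet at a definite angle. To compare the two effects, we weight the submartingale by a small power of the share of $o$ in a Poincar\'e series. For the right exponent, the weight of a meeting is symmetric in the two geodesics, so it does not matter which of the two submartingales increases.

Some of the tools are classical. Convexity of the dilatation in the pair (differential, Jacobian) is familiar from lower semicontinuity theorems \cite{IM}. Linearization near a conformal map goes back to the stability theory of Liouville's theorem \cite{Re}, and the use of compactness to prove inflexibility is due to McMullen \cite{Mc}.

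\subsection*{Organization}
In Section \ref{sec.dil}, we define the averaged dilatation. Section \ref{sec.blow} describes its limits after normalization (Theorem \ref{blow}). In Section \ref{sec.two}, we deduce Theorem \ref{two}. The group $\Ga$ enters only in Section \ref{sec.proof}, where the results above are proved.

\section{Boundary maps and averaged dilatation}\label{sec.dil}

We use the ball model of $X$, with origin $o$ and boundary the unit sphere $\Sp$. The stabilizer $K<G$ of $o$ preserves the Euclidean distance $\|\xi-\eta\|$ on $\Sp$. We regard the Lie algebra $\fg$ of $G$ as a space of vector fields on $\Sp$.

Write $\Sp=N\cup\{\infty\}$, where $N$ is $\R^{n-1}$ or the Heisenberg group. Let $\delta_y\in G$, $y>0$, be the dilations of $N$. We identify $X$ with a subgroup of $G$ by
$$z=(\xi,y)=\xi\delta_y\in N\times(0,\infty),\qquad o=(e,1).$$
Let $|\cdot|$ be the Euclidean norm or the Kor\'anyi gauge on $N$. It satisfies $|\xi\eta|\le|\xi|+|\eta|$, and we scale it so that the inversion $\iota\in K$ satisfies $|\iota\xi|=1/|\xi|$. Set
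$$(r,Q)=(n-1,n-1)\text{ in the real case},\qquad (r,Q)=(2n-2,2n)\text{ in the complex case}.$$
Then $d\vol=y^{-Q-1}d\xi\,dy$ for a Haar measure $d\xi$, and $\vol B_X(R)\asymp e^{QR}$ for $R\ge1$.

Let $\cH\subset T\Sp$ be the horizontal distribution, which is all of $T\Sp$ in the real case. It has rank $r\ge 2$ and carries a $G$-invariant conformal structure. The stabilizer of $\xi$ in $G^\circ$ acts irreducibly on $\cH_\xi$. Over $N$, we identify $\cH$ with $\R^r$ by left translations, and we let $\pi:N\to\R^r$ be the abelianization.

\subsection*{Boundary maps}
Fix $L$. The boundary maps of $(L,L)$-quasi-isometries of $X$ are quasi-M\"obius with a common distortion function. Let $\cQ$ be the set of all quasi-M\"obius homeomorphisms of $\Sp$ with this distortion function. We use the following standard facts (see \cite{Bo}, \cite{Mo}, \cite{Va}, \cite{Pa}, \cite{KR}, and for (Q3) also \cite{Ge}, \cite{Ca}).
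\begin{enumerate}
\item[(Q1)] We have $G\cQ G=\cQ$. For any $f_j\in\cQ$, there are $g_j\in G$ such that a subsequence of $g_jf_j$ converges uniformly to an element of $\cQ$.
\item[(Q2)] Let $f\in\cQ$ fix $\infty$. Then the coordinates of $f$ have horizontal derivatives in $L^Q_{\rm loc}(N)$, and $f$ preserves $\cH$ almost everywhere. The change of variables formula holds with Jacobian $Jf=|\det Df|^{Q/r}$, where $Df$ is the horizontal differential of $\pi\circ f$. Moreover, $0<\|Df\|^Q\le C\,Jf$ almost everywhere, with $C$ depending only on $\cQ$.
\item[(Q3)] A quasi-M\"obius homeomorphism of $\Sp$ whose horizontal differential is conformal almost everywhere belongs to $G$.
\end{enumerate}
Throughout, $a\ll b$ means $a\le Cb$ with $C$ depending only on $X$ and $L$.

\begin{definition}
For $f\in\cQ$ and $h\in G$, set
$$\cD(f):=\inf_{g\in G}\max_{\xi\in\Sp}\|gf(\xi)-\xi\|,\qquad \cD_f(ho):=\cD(fh).$$
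\end{definition}

Since $\cD(fh)\le\op{Lip}(h^{-1})\cD(f)$, the function $\cD_f:X\to[0,2]$ is well defined and continuous. It vanishes at a point if and only if $f\in G$. We note that if $g\in G$ moves all points of $\Sp$ by at most $\e$, and $\e$ is small, then $g=\exp Y$ with $\|Y\|\ll\e$.

\subsection*{A norm on matrices}
Fix $c_1>\dots>c_r>0$ with $\sum c_i=1$, and let $\mathsf c=\op{diag}(c_i)$. For an $r\times r$ matrix $A$ with singular values $\sigma_1\ge\dots\ge\sigma_r$, and a symmetric matrix $B$ with eigenvalues $\mu_1\ge\dots\ge\mu_r$, put
\begin{equation}\label{norm}
\begin{aligned}
\|A\|_*&:=\sum c_i\sigma_i=\max_{O,O'\in \op O(r)}\tr(\mathsf c\,O'AO),\\
\ell(B)&:=\sum c_i\mu_i=\max_{O\in\op O(r)}\tr(\mathsf c\,O^TBO).
\end{aligned}
\end{equation}
The second equalities are von Neumann's trace inequality and its symmetric version. We record three consequences.
\begin{itemize}
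\item $\|A\|_*\ge|\det A|^{1/r}$, with equality only if $A$ is conformal. Likewise $\ell(B)>0$ if $B\ne0$ is trace-free.
\item $\|I+A\|_*=1+\ell\big(\tfrac12(A+A^T)\big)+O(\|A\|^2)$.
\item If $O,O'$ attain the first maximum, then $O'AO$ is diagonal. If $O$ attains the second, then $O^TBO$ is diagonal.
\end{itemize}
For the last statement, differentiate in $O$ and $O'$. In the first case, both $\mathsf c\,O'AO$ and $O'AO\,\mathsf c$ are symmetric. In the second, $O^TBO$ commutes with $\mathsf c$. Since the $c_i$ are positive and distinct, the claim follows.

\subsection*{Averaged dilatation}
Fix a smooth probability density $\varrho$ on $N$ which is positive exactly on $\{|\xi|<1/2\}$. Fix also $0<\lambda\le1/4$; its value, which depends only on $X$, is specified in Lemma \ref{step}. Define a Markov operator on $X$ by
$$P\varphi(z):=\int_N\varphi(z\,\eta\,\delta_\lambda)\varrho(\eta)\,d\eta .$$
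Let $\eta_0,\eta_1,\dots$ be independent with density $\varrho$. The infinite product $\eta_0\,\delta_\lambda(\eta_1)\,\delta_{\lambda}^2(\eta_2)\cdots$ has a smooth density $\chi$, supported in $\{|\xi|\le1\}$, with $\chi(e)>0$. For $z=(\xi_0,y)$, let $\chi_z(\xi):=y^{-Q}\chi(z^{-1}\xi)$. By construction, $z\mapsto\chi_z(\xi)$ is fixed by $P$.

\begin{definition}
For $f\in\cQ$, choose $g\in G$ so that $\hat f=gf$ fixes $\infty$. Set
$$A(z):=\int D\hat f\,\chi_z\,d\xi,\qquad J(z):=\int J\hat f\,\chi_z\,d\xi,$$
and define the \emph{averaged dilatation} by
$$\kappa_f(z):=\max\left\{\frac{\|A(z)\|_*^Q}{J(z)}-1,\ 0\right\}.$$
\end{definition}

The stabilizer of $\infty$ acts on $N$ by similarities. Hence $\kappa_f$ does not depend on $g$, and
\begin{equation}\label{cov}
\kappa_{gfb}(z)=\kappa_f(bz)\qquad\text{for } g\in G\text{ and } b,z\in X.
\end{equation}
Integration by parts and a change of variables give
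\begin{equation}\label{parts}
A(z)=-\int(\pi\circ\hat f)\otimes\nabla_{\cH}\chi_z\,d\xi,\qquad J(z)=\int\chi_z\circ\hat f^{-1}\,d\xi .
\end{equation}

\begin{lemma}\label{sub}
For $f\in\cQ$, the function $\kappa_f$ is continuous, and
$$\kappa_f\le P\kappa_f,\qquad \kappa_f\ll\cD_f.$$
\end{lemma}

\begin{proof}
Continuity is clear from \eqref{parts}. As $Q\ge2$, the function $(A,J)\mapsto\|A\|_*^Q/J$ is convex. Since $PA=A$ and $PJ=J$, Jensen's inequality gives $\kappa_f\le P\kappa_f$. Together with (Q2), it also gives $\kappa_f\ll1$.

By \eqref{cov}, it remains to prove $\kappa_f(o)\ll\cD(f)$ when $\cD(f)$ is small. We can then choose $\hat f$ within $O(\cD(f))$ of the identity. By \eqref{parts}, $A(o)=I+O(\cD(f))$ and $J(o)=1+O(\cD(f))$.
\end{proof}

\section{Blow-ups of boundary maps}\label{sec.blow}

From now on we set $p:=10Q$. The goal of this section is the following.

\begin{theorem}\label{blow}
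Let $f_j\in\cQ$ satisfy $\e_j:=\cD(f_j)>0$ and
\begin{equation}\label{slow}
\cD_{f_j}(z)\le\e_j\,e^{d(o,z)/2}\qquad\text{for all }z\in X.
\end{equation}
After passing to a subsequence, there are continuous functions $\varphi_k\ge 0$ on $X$, $k\in K$, such that $\kappa_{f_jk_j}/\e_j\to\varphi_k$ locally uniformly whenever $k_j\to k$ in $K$. Moreover:
\begin{enumerate}
\item There is $\xi_*\in\Sp$ such that, if $k\infty\ne\xi_*$, then the set $\{\varphi_k>0\}$ accumulates at $k^{-1}\xi_*$.
\item If $P(\varphi_k^p)=\varphi_k^p$, then $\varphi_k$ is a positive constant.
\item If $\varphi_k$ and $\varphi_{k'}$ are positive constants, then $k\infty=k'\infty$.
\end{enumerate}
\end{theorem}

When $\e_j\to0$, the limit is described by a vector field. For a smooth vector field $V$ whose flow preserves $\cH$, the \emph{strain} $\St V$ is the trace-free symmetric endomorphism of $\cH$ measuring the variation of the conformal structure along the flow. It is natural under $G$. Over $N$, it is the trace-free symmetric part of the horizontal differential $D(\pi V)$, and differentiating the formula for the Jacobian gives
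\begin{equation}\label{div}
\op{div}V=\tfrac Qr\tr D(\pi V).
\end{equation}

We call a continuous vector field \emph{contact} if it preserves $\cH$ infinitesimally in the sense of distributions; in the real case this is no condition. Convolution over $G$ approximates it uniformly by smooth contact fields. Hence the statements above hold for it in the sense of distributions. If $\St V=0$, the approximating fields lie in $\fg$ by (Q3), and so $V\in\fg$.

\begin{lemma}\label{lin}
In the setting of Theorem \ref{blow}, suppose that $\e_j\to0$. Replace $f_j$ by an element of $Gf_j$ so that $V_j:=(f_j-\id)/\e_j$ is bounded by $2$. Then a subsequence of $V_j$ converges uniformly to a contact vector field $V$, and the support of $\St V$ contains at least two points.
\end{lemma}

\begin{proof}
We first show that $(V_j)$ is equicontinuous at each $\xi\in\Sp$. Write $\xi=ke$ with $k\in K$. Fix $0<y<1$ and let $h=k\delta_y$. By \eqref{slow}, there are $g_j\in G$ with
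$$\|h^{-1}g_jf_jh-\id\|\le2\e_jy^{-1/2}\quad\text{on }\Sp .$$
Hence $g_jf_j$, and therefore $g_j$, is within $O_y(\e_j)$ of the identity. So $g_j=\exp(\e_jY_j)$ for large $j$, with $(Y_j)$ bounded in $\fg$. On $\{|\eta|\le2\}$, the map $h$ is $O(y)$-Lipschitz. Thus for large $j$, we have $\|g_jf_j-\id\|\ll\e_jy^{1/2}$ on the neighborhood $h\{|\eta|<1\}$ of $\xi$. On this neighborhood,
$$\|V_j+Y_j\|\le O(y^{1/2})+O_y(\e_j).$$
As $(Y_j)$ is equicontinuous and $y$ is arbitrary, equicontinuity follows. We may therefore assume that $V_j$ converges uniformly to a vector field $V$ tangent to $\Sp$.

Let $k_j\to k$ in $K$. There is a convergent sequence $Y'_j\to Y'$ in $\fg$ such that $\hat f_j:=\exp(\e_jY'_j)k_j^{-1}f_jk_j$ fixes $\infty$. Put $\hat V=k^*V+Y'$. In exponential coordinates,
\begin{equation}\label{expand}
\hat f_j^{\pm1}=\id\pm\e_j\hat V+o(\e_j)\quad\text{locally uniformly on }N.
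\end{equation}

We next show that $V$ is contact in the complex case. Write $\xi=(\xi',\xi'')\in\R^r\times\R=N$, so that $\cH$ is the kernel of $d\xi''+\omega(\xi',d\xi')$ for a symplectic form $\omega$. For a left-invariant horizontal field $T$, (Q2) gives $T\hat f_j''+\omega(\hat f_j',T\hat f_j')=0$. In terms of $\hat V_j=(\hat f_j-\id)/\e_j$, this reads
$$T\hat V_j''+\omega(\hat V_j',T\xi')+\omega(\xi',T\hat V_j')=-\omega\big(\hat V_j',\,T\hat f_j'-T\xi'\big).$$
By (Q2), the sequence $T\hat f_j'-T\xi'$ is bounded in $L^Q_{\rm loc}$, so it tends weakly to $0$. Since $\hat V_j$ converges locally uniformly, the right side tends to $0$ as a distribution. The limit equation says that $\hat V$ is contact on $N$. As $k$ is arbitrary, $V$ is contact.

If $V\in\fg$, then $\exp(-\e_jV)f_j=\id+o(\e_j)$, which contradicts $\cD(f_j)=\e_j$. Hence $\St V\neq0$. Finally, $\St V$ is obtained from a continuous field by a first order operator, and $\dim\Sp\ge2$. It therefore cannot be supported at a single point.
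\end{proof}

\noindent{\bf Proof of Theorem \ref{blow}.}
We may assume that $\e_j\to\e\ge0$. We first construct $\varphi_k$ and prove (1).

\emph{Case $\e>0$.} By (Q1), we may assume that $f_j\to f\in\cQ$, and $f\notin G$ because $\e>0$. By \eqref{parts}, the required convergence holds with $\varphi_k=\kappa_{fk}/\e$. Let $\hat f\in Gfk$ fix $\infty$. The Lebesgue differentiation theorem gives
\begin{equation}\label{leb}
\lim_{y\to0}\e\,\varphi_k(\xi,y)=\frac{\|D\hat f(\xi)\|_*^Q}{J\hat f(\xi)}-1\quad\text{for a.e. }\xi\in N.
\end{equation}
The right side is positive exactly where $D\hat f$ is not conformal. By (Q3), the set where $f$ is not conformal has positive measure. Any point $\xi_*$ of its essential support satisfies (1).

\emph{Case $\e=0$.} Let $V$ be given by Lemma \ref{lin}. By \eqref{parts} and \eqref{expand}, the averages associated to $\hat f_j$ are
$$A(z)=I+\e_j\langle D(\pi\hat V),\chi_z\rangle+o(\e_j),\qquad J(z)=1+\e_j\langle\op{div}\hat V,\chi_z\rangle+o(\e_j),$$
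locally uniformly in $z$. In the expansion of $\|A\|_*^Q/J$, the trace terms cancel by \eqref{div}. So the required convergence holds with
\begin{equation}\label{linphi}
\varphi_k(z)=Q\,\ell\big(\langle\St(k^*V),\chi_z\rangle\big).
\end{equation}
As $y\to0$, the functions $\xi\mapsto\langle\St(k^*V),\chi_{(\xi,y)}\rangle$ converge to $\St(k^*V)$ as distributions. Hence any $\xi_*\in\op{supp}\St V$ satisfies (1). Moreover, if $\varphi_k$ is bounded, then $\St(k^*V)$ is a non-zero bounded function on $N$, and
\begin{equation}\label{leb2}
\lim_{y\to0}\varphi_k(\xi,y)=Q\,\ell\big(\St(k^*V)(\xi)\big)\quad\text{for a.e. }\xi\in N.
\end{equation}

We now prove (2). By Lemma \ref{sub}, we have $\varphi_k^p\le(P\varphi_k)^p\le P(\varphi_k^p)$. If equality holds, strict convexity gives $\varphi_k(z\eta\delta_\lambda)=\varphi_k(z)$ for all $z$ and all $|\eta|<1/2$. Thus $\varphi_k(\xi,y)$ is locally constant in $\xi$, hence independent of $\xi$, and it is invariant under $y\mapsto\lambda y$. In particular, it is bounded. By \eqref{leb} or \eqref{leb2}, it has a positive limit as $y\to0$. So it is a positive constant.

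To prove (3), suppose that $\varphi_k$ is a positive constant. If $\e>0$, then \eqref{leb} shows that $\|D\hat f\|_*=t\,(J\hat f)^{1/Q}$ almost everywhere and $\|A\|_*=t\,J^{1/Q}$, for the same constant $t>1$. Hence
$$\|A(z)\|_*\le\int\|D\hat f\|_*\chi_z\,d\xi=t\int(J\hat f)^{1/Q}\chi_z\,d\xi\le t\,J(z)^{1/Q}=\|A(z)\|_*.$$
It follows that a pair $O,O'$ attaining the maximum in \eqref{norm} for $A(z)$ also attains it for $D\hat f(\xi)$, for almost every $\xi\in\{\chi_z>0\}$. On this set, the non-scalar matrices $D\hat f^TD\hat f$ are therefore diagonal in one fixed orthonormal basis. If $\e=0$, then \eqref{linphi} and \eqref{leb2} give
$$\ell\Big(\int\St(k^*V)\chi_z\,d\xi\Big)=\int\ell(\St(k^*V))\chi_z\,d\xi,$$
and the same conclusion holds for the matrices $\St(k^*V)$.

Let $\mathcal E_\xi\subset\cH_\xi$ be the top eigenspace at $\xi$ of the conformal structure pulled back by $f$, respectively of $\St V$. This is a proper non-zero subspace, defined almost everywhere and independently of $k$. The set $\{\chi_z>0\}$ contains any given compact subset of $N$ for suitable $z$. We have thus shown that, on any compact subset of $\Sp-\{k\infty\}$, the field $\mathcal E$ agrees at almost every point with one of finitely many $kNk^{-1}$-invariant distributions.

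Suppose that the same holds for $k'$, and that $k'\infty\ne k\infty$. Then a $kNk^{-1}$-invariant distribution on $\Sp-\{k\infty\}$ and a $k'Nk'^{-1}$-invariant distribution on $\Sp-\{k'\infty\}$ agree on a set of positive measure. Both are real analytic, so they agree on the connected set $\Sp-\{k\infty,k'\infty\}$. They glue to a continuous proper non-zero subbundle of $\cH$, invariant under both groups. These two groups generate $G^\circ$. This contradicts the irreducibility of $\cH_\xi$, and finishes the proof. \qed

\section{Dilatation seen from two base points}\label{sec.two}

For $R>0$, let $\Omega_R:=\{(\xi,y):|\xi|<R,\ y\le1\}$. There is $C_0$, depending only on $X$, such that
\begin{equation}\label{height}
|d(o,z)+\log y|\le C_0\qquad\text{for all }z=(\xi,y)\in\Omega_4 .
\end{equation}

Let $(z_i)_{i\ge0}$ be the Markov chain $z_{i+1}=z_i\eta_i\delta_\lambda$, where $z_0$ is independent of the $\eta_i$ and is uniformly distributed on $\{|\xi|<3,\ \lambda<y\le1\}$ for the measure $d\xi\,dy/y$. Its transition operator is $P$. Let $\tau_i$ be the law of $z_i$, and let $\tau:=\sum_i\tau_i$.

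The height of $z_i$ lies in $(\lambda^{i+1},\lambda^i]$. Its $N$-coordinate is that of $z_0$ multiplied on the right by an independent element of gauge at most $1$. Hence $\tau$ is concentrated on $\Omega_4$, and by \eqref{height},
\begin{equation}\label{occ}
1_{\Omega_2}\,d\vol\ \ll\ e^{Qd(o,z)}\,d\tau(z)\ \ll\ 1_{\Omega_4}\,d\vol .
\end{equation}

For $f\in\cQ$, set
$$\Psi_f:=\kappa_f^p,\qquad\Delta_f:=P\Psi_f-\Psi_f .$$
By Lemma \ref{sub}, these functions are non-negative and uniformly bounded. Thus $\Psi_f(z_i)$ is a bounded submartingale, with expected increments $\Delta_f(z_i)$. To cover all directions from $o$, we use two charts. Define a measure and a function on $X$ by
$$m_f:=\sum_{k\in\{e,\iota\}}k_*\Big(e^{Qd(o,\cdot)}\big(\Psi_{fk}\,\tau_0+\Delta_{fk}\,\tau\big)\Big),\qquad
\Phi_f(z):=\int e^{-5Qd(z,z')}\,dm_f(z').$$
The measure $m_f$ has bounded density, so $\Phi_f$ is finite. Both depend only on the coset $Gf$.

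We write $(x|x')_z=\frac12\big(d(z,x)+d(z,x')-d(x,x')\big)$ for the Gromov product.

\begin{theorem}\label{two}
For each $R_0\ge0$, there is $C=C(X,L,R_0)$ such that for all $f\in\cQ$, $h\in G$ and $z\in X$ with $(o|ho)_z\le R_0$,
$$\cD_f(z)^p\le C\big(\Phi_f(z)+\Phi_{fh}(h^{-1}z)\big).$$
\end{theorem}

\begin{proof}
Suppose not. Then there are $f_j\in\cQ$, $x_j\in X$, and elements $h_{1,j}=e$, $h_{2,j}\in G$ with $(h_{1,j}o|h_{2,j}o)_{x_j}\le R_0$ and
$$j\,\Phi_{f_jh_{l,j}}(h_{l,j}^{-1}x_j)<\cD_{f_j}(x_j)^p\qquad(l=1,2).$$
Let $x_j'$ be a point where $z\mapsto\cD_{f_j}(z)e^{-d(x_j,z)/2}$ attains its maximum. Set $\e_j=\cD_{f_j}(x_j')>0$ and $d_j=d(x_j,x_j')$. Then
\begin{equation}\label{max}
\cD_{f_j}(z)\le\e_j\,e^{(d(x_j,z)-d_j)/2}\qquad\text{for all }z\in X.
\end{equation}
Choose $u_j\in G$ with $u_jo=x_j'$. By \eqref{max}, Theorem \ref{blow} applies to the sequence $f_ju_j$, and it provides functions $\varphi_k$ and a point $\xi_*$. Taking $z=x_j$ in \eqref{max} gives $\cD_{f_j}(x_j)^p\le\e_j^pe^{-5Qd_j}$. Hence for each fixed $R$,
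\begin{equation}\label{small}
m_{f_jh_{l,j}}\big(B(h_{l,j}^{-1}x_j',R)\big)\le e^{5QR}\e_j^p/j=o(\e_j^p).
\end{equation}
We pass to subsequences freely. For the next two steps, fix $l$ and write $h_j=h_{l,j}$.

\emph{Step 1: $d(h_jo,x_j')\to\infty$.}
Otherwise we may assume that $u_j^{-1}h_j\to h\in G$. Choose $k\in\{e,\iota\}$ so that $\xi:=(hk)^{-1}\xi_*$ satisfies $|\xi|\le1$. Write $u_j^{-1}h_jk=k_jb_j^{-1}$ with $k_j\in K$ and $b_j\in X$, and let $k',b$ be their limits. By \eqref{cov},
$$\kappa_{f_jh_jk}(z)/\e_j\to\varphi_{k'}(b^{-1}z).$$
Since $k'^{-1}\xi_*=b^{-1}\xi\neq\infty$, Theorem \ref{blow}(1) shows that this limit is positive on a non-empty open subset of $\Omega_2$. By \eqref{occ}, there is $i$ such that $\liminf_j\e_j^{-p}\,\E\Psi_{f_jh_jk}(z_i)>0$. On the other hand,
$$\E\Psi_{f_jh_jk}(z_i)=\E\Psi_{f_jh_jk}(z_0)+\sum_{i'<i}\E\Delta_{f_jh_jk}(z_{i'})$$
is at most the $m_{f_jh_j}$-measure of a fixed ball centered at $o$. This contradicts \eqref{small}.

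\emph{Step 2: there is $k'\in K$ such that $\varphi_{k'}$ is a positive constant and $u_j^{-1}h_jo\to k'\infty$.}
By Step 1, we can choose $k\in\{e,\iota\}$ so that $b_j:=(h_jk)^{-1}x_j'\in X$ converges to a point $\xi\in N$ with $|\xi|\le1$. Then $h_jkb_j=u_jk_j$ with $k_j\in K$, and we may assume that $k_j\to k'$. For each $R$, the ball $B(b_j,R)$ lies in $\Omega_2$ for large $j$. So \eqref{cov}, \eqref{occ} and \eqref{small} give
$$\int_{B(o,R)}\Delta_{f_ju_jk_j}\,d\vol=o(\e_j^p).$$
Therefore $P(\varphi_{k'}^p)=\varphi_{k'}^p$, and $\varphi_{k'}$ is a positive constant by Theorem \ref{blow}(2). The height of $b_j^{-1}o$ tends to infinity, so $u_j^{-1}h_jo=k_jb_j^{-1}o\to k'\infty$.

\emph{Step 3.}
Let $k_1',k_2'$ be given by Step 2 for $l=1,2$. If $d_j$ is bounded, then $(h_{1,j}o|h_{2,j}o)_{x_j'}$ is bounded. Hence $k_1'\infty\ne k_2'\infty$, which contradicts Theorem \ref{blow}(3).

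If $d_j\to\infty$, fix $t>0$ and consider the point of the segment $[x_j',x_j]$ at distance $t$ from $x_j'$. By \eqref{max}, the value of $\cD_{f_j}$ there is at most $\e_je^{-t/2}$. By Lemma \ref{sub}, the positive constant $\varphi_{k_1'}$ is then $O(e^{-t/2})$. This is impossible for large $t$.
\end{proof}

\section{Rigidity via Poincar\'e series}\label{sec.proof}

Let $M=\Ga\backslash X$ be an $X$-manifold. We deduce the results of the introduction from the following.

\begin{theorem}\label{boundary}
There is $c=c(X,L)>0$ with the following property. Let $f\in\cQ$ satisfy $f\Ga f^{-1}\subset G$. Then for every $x\in M$ and every lift $\tilde x\in X$,
$$\cD_f(\tilde x)\ll\left(\frac{\theta(x)}{\vol B_M(x,1)}\right)^c .$$
\end{theorem}

\begin{remark}
The denominator cannot be omitted. Let $\Ga$ be a lattice in $N=\R^{n-1}$ and let $f$ be a non-conformal linear automorphism. Then $\cD_f$ is a positive constant, while $\theta(x)\to0$ as $x$ goes up the cusp.
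\end{remark}

After conjugating $\Ga$, we may assume that $\tilde x=o$. Let $0<\alpha\le1/2$, to be chosen later, and set $s:=1/(1-\alpha)\in(1,2]$. Until $\alpha$ is chosen, all constants are independent of it. Define
$$Z(z):=\sum_{\ga\in\Ga}e^{-sQd(z,\ga o)},\qquad q_\ga(z):=\frac{e^{-sQd(z,\ga o)}}{Z(z)},\qquad w:=q_e^{\alpha}.$$
The series converges because $s>1$. The function $Z$ is $\Ga$-invariant, and $\sum_\ga q_\ga=1$. Since $1+\alpha s=s$, we have
\begin{equation}\label{W}
W(z):=e^{-Qd(o,z)}w(z)=q_e(z)Z(z)^{1-\alpha}=e^{-sQd(o,z)}Z(z)^{-\alpha}.
\end{equation}
In particular, $\log W$ is $3Q$-Lipschitz. Given $R_0$, define functions with values in $[0,1]$ by
$$\mathsf a(z):=\sum_{\ga}q_\ga(z)e^{-(o|\ga o)_z},\qquad\mathsf b(z):=\sum_{\ga:\,(o|\ga o)_z\le R_0}q_\ga(z).$$

\begin{lemma}\label{step}
There are $\lambda,R_0,C_1$, depending only on $X$, such that for $k\in\{e,\iota\}$, $z=kz_i$ and $z'=kz_{i+1}$,
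$$w(z')\ge\big(1-C_1\alpha\,\mathsf a(z)\big)w(z),\qquad w(z')\mathsf a(z')\le\big(\tfrac12\mathsf a(z)+C_1\mathsf b(z)\big)w(z).$$
\end{lemma}

\begin{proof}
In this proof we keep track of the dependence on $\lambda$. Put
$$v_\ga(z)=d(z,\ga o)-d(z,o),\qquad\sigma_\ga(z)=e^{-(o|\ga o)_z}.$$
Then
\begin{equation}\label{qv}
q_\ga=q_e\,e^{-sQv_\ga},\qquad(o|\ga o)_z=d(o,z)+\tfrac12v_\ga(z)-\tfrac12d(o,\ga o).
\end{equation}
By \eqref{height},
\begin{equation}\label{prog}
d(z,z')\le\log(1/\lambda)+C_0,\qquad d(o,z')\ge d(o,z)+\log(1/\lambda)-2C_0 .
\end{equation}

We have $\|\nabla v_\ga\|=2\sin(\vartheta/2)$, where $\vartheta$ is the angle subtended by $o$ and $\ga o$. By CAT$(-1)$ comparison and the hyperbolic law of cosines, this is at most an absolute constant times $\sigma_\ga$. Since $\log\sigma_\ga$ is $1$-Lipschitz, there is $C_\lambda\ge1$ with
\begin{equation}\label{dv}
|v_\ga(z')-v_\ga(z)|\le C_\lambda\sigma_\ga(z)\le C_\lambda.
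\end{equation}
Consequently the ratio
\begin{equation}\label{ratio}
\frac{q_e(z)}{q_e(z')}=\sum_\ga q_\ga(z)e^{-sQ(v_\ga(z')-v_\ga(z))}
\end{equation}
is at most $1+O_\lambda(\mathsf a(z))$. This proves the first inequality.

By \eqref{prog}, we have $v_\ga(z')\le v_\ga(z)+3C_0$. So \eqref{ratio} gives $q_e(z')\le C_2q_e(z)$ and $w(z')\le C_2w(z)$, where $C_2=e^{6QC_0}$ is independent of $\lambda$. Let $R_0=\log C_\lambda$. If $(o|\ga o)_z>R_0$, the left side of \eqref{dv} is at most $1$, and \eqref{qv} and \eqref{prog} give
$$w(z')q_\ga(z')\sigma_\ga(z')\le C_2^2\,e^{2Q+2C_0+1}\lambda\cdot w(z)q_\ga(z)\sigma_\ga(z).$$
Choose $\lambda\le1/4$ so that the constant on the right is at most $1/2$. For the remaining $\ga$, the left side is $O_\lambda(w(z)q_\ga(z))$ by \eqref{dv}. Summing over $\ga$ proves the second inequality.
\end{proof}

\noindent{\bf Proof of Theorem \ref{boundary}.}
Fix $\lambda$ and $R_0$ as in Lemma \ref{step}. Let $k$ be uniformly distributed in $\{e,\iota\}$ and independent of the chain. Write
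$$\Psi_i=\Psi_{fk}(z_i),\quad\Delta_i=\Delta_{fk}(z_i),\quad w_i=w(kz_i),\quad\mathsf a_i=\mathsf a(kz_i),\quad\mathsf b_i=\mathsf b(kz_i).$$
The conditional expectation of $\Psi_{i+1}$ given $k,z_0,\dots,z_i$ is $\Psi_i+\Delta_i$. Set
$$\mathcal I:=\E[w_0\Psi_0]+\sum_{i\ge0}\E[w_i\Delta_i]=\frac12\int W\,dm_f .$$
This is finite, because $w\le1$ and $\Psi_i$ is bounded.

We first claim that
\begin{equation}\label{B}
\sum_i\E[w_i\mathsf b_i\Psi_i]\ll\mathcal I.
\end{equation}
By Lemma \ref{sub} and \eqref{occ}, the left side is $\ll\int W\,\mathsf b\,\cD_f^p\,d\vol$. For $\ga\in\Ga$, we have $f\ga\in Gf$, and so $\Phi_{f\ga}=\Phi_f$. Theorem \ref{two} with $h=\ga$, together with \eqref{W}, gives
$$\int W\,\mathsf b\,\cD_f^p\,d\vol\ll\sum_\ga\int Z(z)^{1-\alpha}q_e(z)q_\ga(z)\big(\Phi_f(z)+\Phi_f(\ga^{-1}z)\big)\,d\vol(z).$$
The substitution $z\mapsto\ga z$ preserves $Z$ and transforms $q_eq_\ga$ into $q_{\ga^{-1}}q_e$. Hence the two terms have the same sum over $\ga$, and the right side equals $2\int W\Phi_f\,d\vol$. Since $\log W$ is $3Q$-Lipschitz,
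$$\int W(z)e^{-5Qd(z,z')}\,d\vol(z)\ll W(z').$$
Integrating against $m_f$ proves \eqref{B}.

Next, the second inequality of Lemma \ref{step} gives
$$\E[w_{i+1}\mathsf a_{i+1}\Psi_{i+1}]\le\tfrac12\E[w_i\mathsf a_i\Psi_i]+C_1\E[w_i\mathsf b_i\Psi_i]+(C_1+1)\E[w_i\Delta_i].$$
Taking partial sums and using \eqref{B}, we obtain
$$\sum_i\E[w_i\mathsf a_i\Psi_i]\ll\mathcal I .$$
The first inequality of Lemma \ref{step} gives
$$\E[w_{i+1}\Psi_{i+1}]\ge\E[w_i\Psi_i]+\E[w_i\Delta_i]-C_1\alpha\big(\E[w_i\mathsf a_i\Psi_i]+\E[w_i\Delta_i]\big).$$
Summing over $i$, we find $C_3=C_3(X,L)\ge1$ with $\liminf_i\E[w_i\Psi_i]\ge(1-C_3\alpha)\mathcal I$. We now choose $\alpha=1/(2C_3)$. As $\Psi_i\ll1$, Jensen's inequality yields
\begin{equation}\label{I}
\mathcal I\ll\liminf_{i\to\infty}\big(\E[q_e(kz_i)]\big)^\alpha .
\end{equation}

It remains to estimate both sides of \eqref{I}. Let $R_i=(i+1)\log(1/\lambda)+C_0+1$. By \eqref{height} and \eqref{occ}, the point $kz_i$ lies in $B_X(o,R_i)$ within bounded distance of its boundary, and its law has density $O(e^{-QR_i})$. At such a point $z$, we have $q_e(z)\ll1/n_i(z)$, where $n_i(z)=\#\{\ga:d(z,\ga o)<R_i\}$. This number is the multiplicity of the projection $B_X(o,R_i)\to B_M(x,R_i)$. Therefore
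$$\E[q_e(kz_i)]\ll e^{-QR_i}\int_{B_X(o,R_i)}\frac{d\vol}{n_i}=e^{-QR_i}\vol B_M(x,R_i),$$
and so $\mathcal I\ll\theta(x)^\alpha$.

On the other hand, Theorem \ref{two} with $h=e$ and $z=o$ gives
$$\cD_f(o)^p\ll\Phi_f(o)\le\frac1{W(o)}\int W\,dm_f=2Z(o)^\alpha\,\mathcal I .$$
Finally, we have
$$\#\{\ga:d(o,\ga o)\le R\}\cdot\vol B_M(x,1)\le\vol B_X(R+1).$$
As $s>1$ is now fixed, it follows that $Z(o)\ll1/\vol B_M(x,1)$. This proves the theorem with $c=\alpha/p$. \qed

\subsection*{Barycentric extension}
Let $\nu_z$ be the visual probability measure at $z\in X$, and let $\beta_\xi(\cdot)$ be the Busemann function of $\xi$ which vanishes at $o$. For $f\in\cQ$, put
$$H_f(z,z'):=\int_{\Sp}\beta_{f(\xi)}(z')\,d\nu_z(\xi).$$
The function $H_f(z,\cdot)$ is proper and has positive definite Hessian. Its unique minimum point $F_f(z)$ depends smoothly on $z$. Moreover, $F_{\id}=\id$ and $F_{gfh}=gF_fh$ for $g,h\in G$ (\cite{DE}, \cite{BCG}).

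\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
The boundary map $f\in\cQ$ of the deformation conjugates $\Ga$ to the deck group of $M'$. Hence $F_f$ descends to a smooth map $F:M\to M'$ in the given homotopy class. By Theorem \ref{boundary}, it suffices to show that $\|F_f^*g_X-g_X\|_z\ll\cD_f(z)$. By naturality, we may take $z=o$.

The map $f\mapsto H_f$ is Lipschitz from the uniform distance to the $C^3$-norm on any compact subset of $X\times X$. By the implicit function theorem, $F_f(o)$ and $dF_f(o)$ depend continuously on $f$, and in a Lipschitz way near $f=\id$. The latter gives the estimate when $\cD(f)$ is small. The former, with (Q1), gives $\|dF_f(o)\|\ll1$, which covers the remaining case. \qed

\subsection*{Minimizing rays}
Let $E\subset\Sp$ be the set of endpoints of those rays from $o$ which stay in the Dirichlet domain
$$\{z:d(z,o)\le d(z,\ga o)\text{ for all }\ga\in\Ga\}.$$
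This domain is star-shaped about $o$, and its intersection with $B_X(o,R)$ has volume $\vol B_M(x,R)$. Polar coordinates then show that the volume ratio is non-increasing in $R$, and that
$$\theta(x)=\nu_o(E).$$
For $\ga\ne e$, the set $E\cap\ga E$ lies in the null set $\{\xi:\beta_\xi(\ga o)=0\}$. Thus $E$ is a wandering set.

\medskip
\noindent{\bf Proof of Theorem \ref{sullivan}.}
If $\theta(x)=0$ for some $x$, then Theorem \ref{boundary} shows that the boundary map of any deformation lies in $G$. So $M$ is rigid. If the action is conservative, then the wandering set $E$ is null, and hence $\theta(x)=0$.

Suppose that the injectivity radius is at most $r_1$ and that $\nu_o(E)>0$. Along a ray toward a density point of $E$, there are points $x_j$ with $\nu_{x_j}(E)\to1$. Choose $\ga_j\ne e$ with $d(x_j,\ga_jx_j)\le2r_1$. The measures $\nu_{x_j}$ and $\nu_{\ga_jx_j}$ are uniformly comparable, so $\nu_{x_j}(\ga_jE)\to1$ as well. This is impossible, since $E\cap\ga_jE$ is null. \qed

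\medskip
\noindent{\bf Proof of Corollary \ref{inflex}.}
Here constants may depend on $r_0$ and $r_1$. Since $\vol B_M(x,1)$ is bounded below, it suffices to show that $\nu_o(E)$ decays exponentially in $R$. We claim that there is $C$ such that, for $\xi\in E$ and $C\le t\le R-C$, the visual ball $B(\xi,e^{-t})$ contains a ball of radius $e^{-t}/C$ disjoint from $E$. As $\nu_o$ is Ahlfors regular, this porosity implies that the $e^{-t}$-neighborhood of $E$ loses a definite proportion of its measure each time $t$ increases by a suitable constant. This gives the desired decay.

Suppose that the claim fails with $C=j$ for some $\Ga_j,E_j,\xi_j,t_j$. Conjugate $\Ga_j$ so that the point at distance $t_j+\frac12\log j$ on the ray toward $\xi_j$ becomes the origin, and denote the former origin by $o_j$. Along a subsequence, $o_j\to\zeta\in\Sp$, the sets $E_j$ become dense in $\Sp$, and $\Ga_j$ converges geometrically to a torsion-free discrete group $\Ga_\infty$ whose quotient has injectivity radius in $[r_0,r_1]$ everywhere.

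Every $z\in X$ is a limit of points on rays from $o_j$ to $E_j$, and these points lie in the Dirichlet domains centered at $o_j$. Hence $\beta_\zeta(z)\le\beta_\zeta(\ga z)$ for all $z\in X$ and $\ga\in\Ga_\infty$. Applying this to $\ga^{-1}$ gives equality, so $\Ga_\infty$ fixes $\zeta$ and preserves its horospheres. It therefore acts freely and discretely by isometries of the gauge metric on $\Sp-\{\zeta\}\simeq N$. Consequently the injectivity radius tends to infinity along any geodesic leading away from $\zeta$. This is a contradiction. \qed

\end{document}
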